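\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}

\begin{document}

\title[Proper maps and finite volume quotients]
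{Proper holomorphic maps between bounded domains\\ admitting a finite volume quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the proper holomorphic maps between equidimensional bounded
pseudoconvex domains that have quotients of finite K\"ahler--Einstein volume.
Each such map is the product of a biholomorphism with finite Blaschke products
on disc factors. Thus Alexander's theorem on proper self-maps of the ball holds
for a domain of this class exactly when it has no disc factor. Nothing is
assumed about the boundary, the topology, or the curvature in the cusps.

In particular, the result applies to every bounded pseudoconvex domain that
uniformizes a quasi-projective manifold. The proof rescales the map along
Brownian paths and studies the stationary limits of its volume defect.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Proper holomorphic maps and finite volume quotients}

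The unit disc $\DD$ has proper holomorphic self-maps of every degree. In
contrast, Alexander \cite{Ale77} proved that a proper holomorphic self-map of
the ball in $\CC^n$, $n\geq2$, is an automorphism. It is a long-standing
problem to decide which bounded domains share this rigidity; see the surveys
\cite{Bed84,PSS17}.

Two kinds of hypotheses have been successful. The first is regularity of the
boundary, as in the theorem of Bedford and Bell \cite{BB82} on real analytic
pseudoconvex domains. The second is continuous symmetry. Henkin and Novikov
\cite{HN84}, following Tumanov and Henkin, extended Alexander's theorem to
irreducible bounded symmetric domains, and Seo \cite{Seo18} treated the
reducible ones.

The bounded domains that arise in uniformization usually have neither
property. What they have instead is a large discrete group.

\begin{definition}
A bounded pseudoconvex domain $\Omega\subset\CC^n$ has \emph{finite covolume}
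if there is a discrete subgroup $\Gamma\subset\Aut(\Omega)$ such that
$\Omega/\Gamma$ has finite volume for the complete K\"ahler--Einstein metric.
\end{definition}

Examples are the bounded symmetric domains, the bounded domains with a compact
quotient, the Teichm\"uller spaces, and the domains by which Griffiths
\cite{Gri71} uniformized a Zariski neighbourhood of any point of a smooth
variety. For rigidity results on this class, see \cite{KLW,Zim21,PW26}. By
Zimmer \cite{Zim21}, such a domain with $C^2$ boundary is biholomorphic to the
ball, so the usual boundary methods give nothing new here. This raises the
question: \emph{does Alexander's theorem hold for domains of finite covolume?}

Our main result says that disc factors are the only obstruction.

\begin{theorem}\label{t:main}
Let $\Omega,\Omega'\subset\CC^n$ be domains of finite covolume, and let
$f\colon\Omega\to\Omega'$ be a proper holomorphic map. Then there are an
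integer $m\geq0$, a complex manifold $\Omega_0$, and biholomorphisms
$\Omega\cong\DD^m\times\Omega_0\cong\Omega'$ under which
\[
f(\zeta_1,\dots,\zeta_m,y)=(b_1(\zeta_1),\dots,b_m(\zeta_m),y),
\]
where $b_1,\dots,b_m$ are finite Blaschke products.
\end{theorem}

The closest published results known to us are those on symmetric domains
quoted above, and we use them in the last step of the proof. The main
difficulty comes from the cusps of $\Omega/\Gamma$, where only the Ricci
curvature is controlled.

\begin{remark}[Strategy of the proof of Theorem \ref{t:main}]
The discriminant of $f$ is a bounded holomorphic function. Consequently,
Brownian motion moves away from the branch locus, and $f$ is asymptotically
isometric along almost every path. So near each late return of the path to a
compact part of $\Omega/\Gamma$, the map $f$ is close to a biholomorphism.
That biholomorphism might change during an excursion into a cusp, and we do not
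try to follow it.

We follow instead the volume defect of $f$, which obeys a Harnack inequality
even in the cusps. Suppose that $\Aut(\Omega)$ is discrete and that $f$ is not
biholomorphic. The normalized errors then converge to vector fields whose
volume defect tends to infinity along Brownian paths. An ergodic argument shows
that this is incompatible with the decay of the defect of $f$.

Rescaling by automorphisms goes back to Wong \cite{Won77} and Frankel
\cite{Fra89}. For Brownian motion on covering spaces see Lyons--Sullivan
\cite{LS84}. The passage to a stationary measure is in the spirit of
Furstenberg \cite{Fur63}.
\end{remark}

\subsection{Applications of Theorem \ref{t:main}}

We first record the answer to the question above.

\begin{corollary}\label{c:self}
For a domain $\Omega$ of finite covolume, the following are equivalent.
\begin{enumerate}
\item Every proper holomorphic self-map of $\Omega$ is an automorphism.
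\item $\Omega$ is not biholomorphic to $\DD\times\Omega_1$ for any complex
manifold $\Omega_1$.
\end{enumerate}
Under these conditions, every proper holomorphic map from $\Omega$ to an
equidimensional domain of finite covolume is a biholomorphism.
\end{corollary}

Condition (2) holds whenever $\Aut(\Omega)$ is discrete. In the algebraic
setting the volume hypothesis is automatic.

\begin{corollary}\label{c:qp}
Theorem \ref{t:main} and Corollary \ref{c:self} hold for bounded pseudoconvex
domains that are unramified Galois covers of quasi-projective manifolds.
\end{corollary}

To handle continuous symmetries, we need a finite volume form of the splitting
theorem that Nadel \cite{Nad90} and Frankel \cite{Fra95} proved for compact
quotients. We know no published reference for it, so we include a proof. Its
outline is theirs: a Bochner argument, followed by a harmonic map.

\begin{theorem}[{cf.~\cite{Nad90,Fra95}}]\label{t:split}
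A domain $\Omega$ of finite covolume is a K\"ahler product $S\times N$, where
$S$ is a bounded symmetric domain, $\Aut(N)$ is discrete, and $N/\Aut(N)$ has
finite volume. Either factor may be a point. Moreover,
$\Aut(\Omega)=\Aut(S)\times\Aut(N)$.
\end{theorem}

\subsection{Further questions and examples}

Both the finite volume and the bounded realization are needed in Theorem
\ref{t:main}; see Examples \ref{e:sym} and \ref{e:fermat}. Our proof uses a
lattice, and it does not answer the following question.

\begin{prob}
Does Corollary \ref{c:self} hold for every bounded domain on which the full
automorphism group acts cocompactly?
\end{prob}

Section \ref{s:not} collects the analytic tools, and Section \ref{s:split}
proves Theorem \ref{t:split}. We rescale proper maps in Section \ref{s:asym}
and study self-maps near the identity in Section \ref{s:id}. These are combined
in Section \ref{s:proof}. The examples are in Section \ref{s:ex}.

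\section{Notation and terminology}\label{s:not}

\subsection{K\"ahler--Einstein metrics and the volume defect}

K\"ahler--Einstein metrics are normalized by $\operatorname{Ric}\omega=-\omega$.
We write $\Delta=\tr_\omega\ddb$, we denote the distance by $d$, and $B(z,r)$
is the closed metric ball. The letter $C$ stands for a constant that may change
from line to line.

A bounded pseudoconvex domain $\Omega$ has a unique complete
K\"ahler--Einstein metric $\omega$. It satisfies $\omega=\ddb\varrho$, where
$\varrho=\log\det(g_{j\bar k})$ tends to $+\infty$ at $\partial\Omega$
\cite{MY83}. We fix a point $o\in\Omega$. We freely use the Laplacian and
volume comparison theorems, and the gradient estimate and Harnack inequality of
Cheng--Yau \cite{CY75}. These need only a lower Ricci bound. In particular,
bounded holomorphic functions on $\Omega$ are Lipschitz for $d$, with a
constant depending only on $n$ and the sup norm.

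Let $F\colon(M,\omega)\to(M',\omega')$ be a holomorphic map between
$n$-dimensional K\"ahler--Einstein manifolds, with Jacobian not identically
zero. Its \emph{volume defect} is
\[
\psi_F\coloneqq-\log\bigl((F^*\omega')^n/\omega^n\bigr).
\]
Off the critical locus we have $F^*\omega'=\omega-\ddb\psi_F$. By the
Poincar\'e--Lelong formula and the arithmetic-geometric mean inequality,
\begin{equation}\label{eq:super}
\Delta\psi_F\leq n-ne^{-\psi_F/n}\leq\psi_F
\end{equation}
on $M$ in the sense of distributions. The next lemma is the local form of the
Schwarz lemma for volume forms \cite{Yau78,MY83}.

\begin{lemma}\label{l:schwarz}
If $B(x,r)\subset M$ is compact, then
$e^{-\psi_F(x)/n}\leq1+C(r^{-1}+r^{-2})$ with $C=C(n)$. In particular,
$\psi_F\geq0$ if $M$ is complete.
\end{lemma}

\begin{proof}
The function $w=e^{-\psi_F/n}$ satisfies $\Delta\log w\geq w-1$. Evaluate this
at a maximum point of $(r^2-d(x,\cdot)^2)^2w$, using Laplacian comparison in
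the barrier sense. This bounds the maximum by $r^4+C(r^3+r^2)$.
\end{proof}

For $\psi\colon\Omega\to[0,\infty]$, put $m_\psi(z)\coloneqq\inf_{B(z,1)}\psi$.

\begin{lemma}\label{l:harnack}
There is $\Lambda=\Lambda(n)$ such that
$m_\psi(z')\geq e^{-\Lambda d(z,z')}m_\psi(z)$ for every nonnegative lower
semicontinuous supersolution of $\Delta\psi\leq\psi$ on $\Omega$.
\end{lemma}

\begin{proof}
For large $\Lambda$, Laplacian comparison shows that
$\beta=e^{-\Lambda(d(z,\cdot)-1)}$ satisfies $\Delta\beta\geq\beta$ outside
$B(z,1)$. Since $\beta$ tends to zero at infinity, the maximum principle gives
$\psi\geq m_\psi(z)\min(1,\beta)$. Now take the infimum over $B(z',1)$.
\end{proof}

\subsection{Holomorphic vector fields}

We identify a holomorphic vector field $W$ on $\Omega$ with a map
$\Omega\to\CC^n$ and with the corresponding real field. Put
$\psi_W\coloneqq-\dv W$, where $\dv$ is the Riemannian divergence. This is the
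derivative of the volume defect along the flow. Hence
\begin{equation}\label{eq:field}
\mathcal L_W\omega=-\ddb\psi_W,\qquad\Delta\psi_W=\psi_W .
\end{equation}
Killing fields of a complete metric are complete. So the Lie algebra $\fg$ of
$\Aut(\Omega)$ consists of the fields with $\psi_W=0$. For $\xi\in\fg$, the
Einstein equation shows that the gradient of $\mu_\xi\coloneqq\dv(J\xi)$ is a
fixed positive multiple of $J\xi$.

The Bochner formula gives
\begin{equation}\label{eq:bochner}
\Delta\log\textstyle\sum_i|\sigma_i|^2\geq k
\end{equation}
for finitely many holomorphic sections $\sigma_i$ of $\wedge^kT_\Omega$, not
all zero.

\subsection{Brownian motion}

Let $Z_t$ be the diffusion on $\Omega$ with generator $\Delta$, and let
$\PP_z,\EE_z$ refer to the starting point $z$. The Ricci bound implies that
$Z_t$ exists for all time and that, uniformly in $z$,
\begin{equation}\label{eq:radial}
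\EE_z\sup_{t'\leq t}d(z,Z_{t'})^2\leq C(1+t^2);
\end{equation}
see \cite[Chapter 3]{Hsu02}.

Suppose that $\Omega/\Gamma$ has finite volume. We write $\PP,\EE$ when $Z_0$
is uniformly distributed in a fundamental domain. The image of $Z_t$ in
$\Omega/\Gamma$ is then stationary and ergodic. Since the heat kernel is
symmetric, $(Z_0,Z_t)$ and $(Z_t,Z_0)$ have the same law modulo the diagonal
action of $\Gamma$. The mean of a $\Gamma$-invariant function $b$ over
$\Omega/\Gamma$ is denoted by $\langle b\rangle$.

\begin{lemma}\label{l:fatou}
Let $h\not\equiv0$ be a bounded holomorphic function on $\Omega$. From any
starting point, almost surely $h(Z_t)$ has a limit $h_\infty\neq0$, and
$\sup_{B(Z_t,R)}|h-h_\infty|\to0$ for every $R$.
\end{lemma}

\begin{proof}
The bounded martingale $h(Z_t)$ converges. Almost surely $h(Z_1)\neq0$, and
$\log|h|$ is subharmonic and bounded above. Hence
$\EE_{Z_1}\log|h_\infty|\geq\log|h(Z_1)|>-\infty$, so $h_\infty\ne0$.

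Put $g(z)=\EE_z|h_\infty|^2-|h(z)|^2$. Martingale convergence gives
$g(Z_t)\to0$. For fixed $z$, the function $z'\mapsto\EE_{z'}|h_\infty-h(z)|^2$
is harmonic, dominates $|h(z')-h(z)|^2$, and equals $g(z)$ at $z$. By the
Harnack inequality it is at most $C_Rg(z)$ on $B(z,R)$.
\end{proof}

Applied to the coordinates, the lemma shows that the Euclidean diameter of
$B(Z_t,R)$ tends to zero almost surely.

\section{The symmetric factor: Proof of Theorem \ref{t:split}}\label{s:split}

In this section $\Omega/\Gamma$ has finite volume. The following two lemmas
replace integration by parts on a compact quotient.

\begin{lemma}\label{l:growth}
Every $\xi\in\fg$ satisfies $|\xi(z)|\leq Ce^{Cd(o,z)}$.
\end{lemma}

\begin{proof}
For an $\mathbb R$-complete holomorphic field $\xi$ on a Stein manifold, the
forward and backward existence times of $J\xi$ are positive
plurisuperharmonic functions \cite[Section 2]{For96}. By Lemma
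\ref{l:harnack}, the flow $\phi_t$ of $J\xi$ is therefore defined on $B(z,2)$
for $|t|\leq t_z\coloneqq ce^{-\Lambda d(o,z)}$, with $c>0$ independent of $z$.

The function $\lambda(t)=-\psi_{\phi_t}(z)$ has derivative $\mu_\xi(\phi_tz)$,
which is nondecreasing. Moreover $\lambda(0)=0$, and $\lambda(\pm t_z)\leq C$
by Lemma \ref{l:schwarz}. Convexity gives $|\mu_\xi(z)|\leq C/t_z$. Since
$\Delta\mu_\xi=\mu_\xi$, the gradient estimate yields the assertion.
\end{proof}

\begin{lemma}\label{l:drift}
Let $v\not\equiv-\infty$ be locally the sum of a subharmonic function and a
smooth function. Suppose that $v\leq C(1+d(o,\cdot))$ and $\Delta v\geq b$,
where $b$ is continuous, $\Gamma$-invariant and bounded below. Assume one of
the following.
\begin{enumerate}
\item For every $\gamma\in\Gamma$, the functions $v\circ\gamma$ and $v$ differ
by a constant.
\item We have $v\leq v_0$ for a continuous $\Gamma$-invariant function $v_0$.
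\end{enumerate}
Then $\langle b\rangle\leq0$.
\end{lemma}

\begin{proof}
By truncation we may assume that $b$ is bounded. Put
$Y_t=(v(Z_t)-v(Z_0))/t$. The process $v(Z_t)-\int_0^tb(Z_{t'})\,dt'$ is a local
submartingale. By \eqref{eq:radial}, it has an integrable upper bound on each
bounded time interval. The ergodic theorem thus gives
$\liminf_t\EE_zY_t\geq\langle b\rangle$ for almost every $z$. Also
$\limsup_t\EE_z(Y_t^+)^2\leq C'$, with $C'$ independent of $z$.

Let $T_K(x)=\max(-K,\min(x,K))$. Since $T_K(x)\geq x-(x^+)^2/K$, Fatou's lemma
gives
\[
\liminf_{t\to\infty}\EE\,T_K(Y_t)\geq\langle b\rangle-C'/K .
\]
In case (1), $Y_t$ is an antisymmetric $\Gamma$-invariant function of
$(Z_0,Z_t)$, so $\EE\,T_K(Y_t)=0$. In case (2), the law of $v_0(Z_t)$ does not
depend on $t$, so $Y_t^+\to0$ in probability. In both cases the left side is at
most zero. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split}]
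We may assume that $\fg\neq0$.

\smallskip
\emph{Step 1. The algebra $\fg$ is semisimple without compact factors.}
If $\fg$ is not semisimple, it has a nonzero abelian ideal $\mathfrak a$ that
is invariant under all automorphisms. Let $\xi_1,\dots,\xi_k$ be a basis. The
closure of $\exp\mathfrak a$ is abelian and acts properly and effectively, so
its principal isotropy group is trivial. The orbits of $\mathfrak a$ are
isotropic for $\omega$, because $\xi_i\mu_{\xi_j}=\mu_{[\xi_i,\xi_j]}=0$.
Therefore the $\xi_i$ are independent over $\CC$ at a general point.

The function $v=\log|\xi_1\wedge\dots\wedge\xi_k|^2$ satisfies Lemma
\ref{l:drift}(1) with $b=k$, by \eqref{eq:bochner} and Lemma \ref{l:growth}.
This is a contradiction. If the sum of the compact simple ideals were nonzero,
we would get the same contradiction from $v=\log\sum|\xi_i|^2$, for a basis of
that sum orthonormal for minus the Killing form.

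\smallskip
\emph{Step 2. An equivariant harmonic map.}
Let $\mathcal P$ be the Hadamard manifold of inner products on $\fg$. Those
defined by Cartan involutions form a complete totally geodesic submanifold
$S$. It is the symmetric space of $\fg$, and $\Aut(\Omega)$ acts on it
isometrically. For large $a$, Lemma \ref{l:growth} and volume comparison allow
us to define
\[
q_z(\xi,\xi)=\int_\Omega e^{-a\,d(z,w)}|\xi(w)|^2\,\omega^n(w).
\]
We have $q_{z'}\leq e^{a\,d(z,z')}q_z$, so $z\mapsto q_z\in\mathcal P$ is
Lipschitz. It is $C^1$ by dominated convergence, since cut loci have measure
zero. Composing with the nearest point projection, we obtain an
$\Aut(\Omega)$-equivariant $C^1$ map $\pi_0\colon\Omega\to S$ of bounded energy
density.

By \cite[Sections 3 and 4]{LT91}, the harmonic map heat flow $\pi_t$ starting
at $\pi_0$ exists for all time. It is the unique solution whose energy density
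is bounded on bounded time intervals. Hence $\pi_t$ is equivariant.

Use $\Gamma$-invariant cut-off functions whose gradients tend uniformly to
zero. They show that the energy of $\pi_t$ on $\Omega/\Gamma$ is nonincreasing
and that $\int_0^\infty\int_{\Omega/\Gamma}|\partial_t\pi_t|^2<\infty$. The
Bochner inequality and the parabolic mean value inequality then bound
$|d\pi_t|$ on compact sets, uniformly in $t$. By equivariance,
$|\xi_S(\pi_t(o))|\leq C|\xi(o)|$, where $\xi_S$ is the field induced on $S$ by
$\xi\in\fg$. The function $x\mapsto\max_{\|\xi\|=1}|\xi_S(x)|$ is proper on
$S$, so $\pi_t(o)$ stays bounded. Along a suitable sequence of times, $\pi_t$
therefore converges to an $\Aut(\Omega)$-equivariant harmonic map
$\pi\colon\Omega\to S$ with finite energy on $\Omega/\Gamma$. Equivariance
makes $\pi$ a surjective submersion.

\smallskip
\emph{Step 3. The map $\pi$ is holomorphic.}
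Write $\fg=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition at
$\pi(z)$. Regard $\vartheta=\partial\pi$ as a $(1,0)$-form with values in
$\mathfrak p_\CC\subset\operatorname{End}(\fg_\CC)$. The Siu--Sampson formula
\cite{Siu80,Sam86} applies to harmonic maps of finite energy, by the same
cut-off functions (cf.~\cite{Cor92}). It gives $d_\nabla\vartheta=0$ for the
metric connection, and it shows that the values of $\vartheta$ at each point
commute.

Work on a small open set where the joint eigenvalues of $\vartheta$ have
constant multiplicities. Let $\alpha$ be one of them; it is a $(1,0)$-form. Let
$\Pi$ be the projection onto its generalized eigenspace. With respect to $\Pi$,
the form $\nabla\Pi$ is off-diagonal and $\vartheta$ is block diagonal. Hence
$d\tr(\Pi\vartheta)=\tr(\nabla\Pi\wedge\vartheta)=0$, that is, $d\alpha=0$.
Equivariance gives $\mathcal L_\xi\alpha=0$ for $\xi\in\fg$. It follows that
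$\alpha(\xi)$ is constant and that $\alpha([\xi,\xi'])=0$. As $\fg=[\fg,\fg]$,
every $\vartheta(\xi)$ is nilpotent.

The complex span $\mathfrak w$ of the $\vartheta(\xi)$ at a point is thus
abelian and isotropic for the Killing form $\kappa$. The vectors
$\vartheta(\xi)+\overline{\vartheta(\xi)}=\xi_S$ span $\mathfrak p$, so
$\mathfrak p_\CC=\mathfrak w\oplus\overline{\mathfrak w}$. From
\[
\kappa([\mathfrak k,\mathfrak w],\mathfrak w)
=\kappa(\mathfrak k,[\mathfrak w,\mathfrak w])=0
\]
we get $[\mathfrak k,\mathfrak w]\subset\mathfrak w$. Therefore $\mathfrak w$
defines an invariant complex structure on $S$.

If $w\in\mathfrak w$ commutes with $\bar w$, then $w$ is normal and nilpotent,
hence zero. The image of $\vartheta$ is abelian and contains $\mathfrak w$, so
it equals $\mathfrak w$. There are only finitely many invariant complex
structures on $S$. Thus $\pi$ is holomorphic for one of them on an open set,
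and hence everywhere by real analyticity.

\smallskip
\emph{Step 4. The bundle $\ker d\pi$ is parallel.}
Take the Harish-Chandra realization $S\subset\CC^r$, with K\"ahler--Einstein
metric $\omega_S=\ddb\varrho_S$. The function $e=\tr_\omega\pi^*\omega_S$ is
$\Gamma$-invariant. It is bounded, because bounded holomorphic functions are
uniformly Lipschitz and $S$ is homogeneous.

Let $\mathfrak q_0\subset\fg_\CC$ be the subspace inducing the constant fields
on $S$, with basis $\xi_i$ inducing $\partial/\partial s_i$. Put
\[
v=\log|\xi_1\wedge\dots\wedge\xi_r|^2-\varrho_S\circ\pi .
\]
Then $\Delta v\geq r-e$, and $v\leq C(1+d(o,\cdot))$.

We check condition (2) of Lemma \ref{l:drift}. Every translate of
$\mathfrak q_0$ under $\Aut(S)$ has the form
$\mathfrak q_x=\{s\mapsto\mathsf B(s,x)\eta\mid\eta\in\CC^r\}$ with $x\in S$.
Here $\mathsf B$ is the Bergman operator, which is invertible on
$S\times\overline S$ \cite{Loo77}. So the compact invariant family
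$\{\mathfrak q_x\}_{x\in\overline S}$ consists of subspaces that span $T_sS$ at
every $s\in S$. For a generator $\sigma$ of $\wedge^r\mathfrak q_x$, consider
$\log(|\sigma(z)|^2/|\sigma_S(\pi(z))|^2)$. Its maximum over $x\in\overline S$
is a continuous invariant function $v_0(z)\geq v(z)$. Hence
$\langle e\rangle\geq r$.

Next, let $\beta=\pi^*(ds_1\wedge\dots\wedge ds_r)$ and
$v'=\log|\beta|^2+\varrho_S\circ\pi$. This is the logarithm of the product of
the nonzero eigenvalues of $\pi^*\omega_S$. So it is invariant and bounded
above. The Bochner formula reads
\[
\Delta v'=e-r+|A|^2,
\]
where $A$ is the second fundamental form of
$\CC\beta\subset\wedge^rT^*_\Omega$. Lemma \ref{l:drift} gives
$\langle e\rangle-r+\langle|A|^2\rangle\leq0$. Thus $A=0$, and $\ker d\pi$ is
parallel.

\smallskip
\emph{Step 5. Conclusion.}
By de Rham's theorem, the universal cover of $\Omega$ is a K\"ahler product
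$M_1\times M_2$, and $\pi$ induces a local biholomorphism $M_1\to S$. The
fields in $\fg$ project to complete fields on $M_1$ that lift those on $S$. So
this map is a covering, hence an isomorphism. Deck transformations preserve
$\pi$ and therefore act trivially on $M_1$. We obtain $\Omega=S\times N$.

A Killing holomorphic field of $N$ gives an element of $\fg$ that acts
trivially on $S$, so it vanishes by Step 1. Thus $\Aut(N)$ is discrete.
Automorphisms of $\Omega$ preserve $\ker d\pi$ and its orthogonal complement,
so they are products. Finally, $\Gamma$ has a fundamental domain
$D_S\times D_N$, where $D_S$ and $D_N$ are fundamental domains for the kernel
and the image of $\Gamma\to\Aut(N)$. Hence $D_N$ has finite volume.
\end{proof}

\section{Proper maps along Brownian paths}\label{s:asym}

Let $\Omega=S\times N$ and $\Omega'=S'\times N'$ be domains of finite covolume
in $\CC^n$, split as in Theorem \ref{t:split}. Objects attached to $\Omega'$
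carry a prime.

\begin{definition}
An \emph{asymptotic embedding} of $\Omega$ in $\Omega'$ is a sequence of
injective holomorphic maps $f_j\colon U_j\to\Omega'$ on open subsets of
$\Omega$ such that every compact subset of $\Omega$ lies in $U_j$ for large
$j$, and $\psi_{f_j}\to0$ locally uniformly.
\end{definition}

\begin{lemma}\label{l:embed}
If there is an asymptotic embedding $(f_j)$, then $\dim\fg'\leq\dim\fg$. If
equality holds, there are $\alpha_j\in\Aut(\Omega')$ such that a subsequence of
$\alpha_j\circ f_j$ converges to a biholomorphism $\Omega\to\Omega'$.
\end{lemma}

\begin{proof}
The functions $v_j=-\psi_{f_j}$ satisfy
\[
\omega_j\coloneqq f_j^*\omega'=\omega+\ddb v_j>0,\qquad
\omega_j^n=e^{v_j}\omega^n .
\]
This equation has the solution $0$, near which it is smooth and uniformly
elliptic. Savin's theorem \cite{Sav07} gives interior $C^{2,\alpha}$ bounds for
solutions that are sufficiently small in $C^0$. By Schauder estimates,
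$\omega_j\to\omega$ smoothly on compact sets. Path lifting then shows that
$f_j(B(o,R+1))\supset B(f_j(o),R)$ for fixed $R$ and large $j$.

After composing with automorphisms of $S'$, we may write $f_j(o)=(s',y_j)$ with
$s'$ fixed. For $\xi\in\fg'$, the field $f_j^*\xi$ is Killing for $\omega_j$,
and the $\omega_j$-norm of its $1$-jet at $o$ does not depend on $j$. A Killing
field is recovered from its $1$-jet by a linear differential equation along
paths. So, along a subsequence, $\xi\mapsto\lim f_j^*\xi$ is an injective
linear map $\iota\colon\fg'\to\fg$. This proves the inequality.

Assume that $\iota$ is onto. Suppose that a subsequence of $y_j$ leaves every
compact subset of $N'/\Aut(N')$. The volume of $B(y_j,1)$ is bounded below,
since this holds for $B(f_j(o),1)$. The volume of its image in $N'/\Aut(N')$
tends to zero. Therefore the number of $\theta\in\Aut(N')$ with
$d(\theta y_j,y_j)\leq2$ tends to infinity.

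The corresponding maps $f_j^{-1}\circ(\id\times\theta)\circ f_j$ are
$\omega_j$-isometries, defined on any given compact set for large $j$. Their
$1$-jets at $o$ are distinct and lie in a fixed compact set. Taking the
quotient of two maps with nearby jets, we get isometries $\sigma_j$ of the same
form whose jets are at distance $\varepsilon_j>0$ from that of the identity,
with $\varepsilon_j\to0$.

Isometries commute with exponential maps, so $(\sigma_j-\id)/\varepsilon_j$ is
locally bounded. A subsequence converges to a nonzero field $Y\in\fg$. Since
$\sigma_j$ preserves every $f_j^*\xi$, the field $Y$ commutes with
$\iota(\fg')=\fg$. This is impossible, because $\fg$ has trivial centre.

We may therefore choose $\alpha_j$ so that $\alpha_jf_j(o)$ stays in a compact
set. A subsequence of $\alpha_jf_j$ converges to an injective holomorphic local
isometry. It is surjective because $\omega$ is complete.
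\end{proof}

Now let $f\colon\Omega\to\Omega'$ be proper, hence a finite branched covering.
Choose a linear form $\ell$ that separates the points of one unramified fibre,
and put
\[
P(w,T)=\prod_{z\in f^{-1}(w)}(T-\ell(z)),
\]
with multiplicities. The coefficients of $P$ and its discriminant
$D\not\equiv0$ are bounded holomorphic functions on $\Omega'$.

Let $G(c,R)$ be the set of $z\in\Omega$ such that $|D\circ f|\geq c$ on
$B(z,R)$ and the Euclidean diameter of $B(z,R)$ is at most $1/R$. We call a
sequence $\gamma_j\in\Gamma$ \emph{good} if $\gamma_jz_j\in G(c,R_j)$ for some
$c>0$, some $R_j\to\infty$, and some relatively compact sequence $z_j$ in
$\Omega$. By Lemma \ref{l:fatou}, almost surely $(D\circ f)_\infty\neq0$ and
\begin{equation}\label{eq:good}
Z_t\in G(c,R)\text{ for large }t,\qquad
\text{whenever }0<c<|(D\circ f)_\infty|\text{ and }R>0 .
\end{equation}
Since Brownian motion on $\Omega/\Gamma$ is recurrent, good sequences exist.

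\begin{proposition}\label{p:rescale}
If $(\gamma_j)$ is good, there are $\alpha_j\in\Aut(\Omega')$ such that a
subsequence of $\alpha_j\circ f\circ\gamma_j$ converges to a biholomorphism
$\Omega\to\Omega'$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:embed}, it suffices to show that the maps $f\circ\gamma_j$ give
an asymptotic embedding, and that there is also one in the opposite direction.

Where $|D|\geq c$, distinct points of a fibre are a definite Euclidean distance
apart. So $f\circ\gamma_j$ is injective on $B(z_j,R_j)$ for large $j$.

Since $D$ is Lipschitz, $f$ is unramified over a ball of radius $r=r(c)>0$
about any point where $|D|\geq c$. Apply Lemma \ref{l:schwarz} to the inclusion
of $(\{D\circ f\neq0\},f^*\omega')$ in $(\Omega,\omega)$, whose volume defect
is $-\psi_f$. It gives $\psi_f\leq C_0$ on $\{|D\circ f|\geq c\}$. Thus
$\psi_j=\psi_f\circ\gamma_j$ is smooth on $B(z_j,R_j)$, with values in
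$[0,C_0]$.

Fix $\varepsilon\in(0,1)$ and $R>\min\varrho+C_0/\varepsilon$. For large $j$,
the maximum of $\psi_j-\varepsilon\varrho$ on the compact set
$\{\varrho\leq R\}$ is attained at an interior point. There
$\omega-\ddb\psi_j\geq(1-\varepsilon)\omega$, which gives
$\psi_j\leq-n\log(1-\varepsilon)$. Consequently,
\[
0\leq\psi_j\leq-n\log(1-\varepsilon)+\varepsilon(\varrho-\min\varrho)
\quad\text{on }\{\varrho\leq R\}.
\]
As $\varepsilon$ is arbitrary, $\psi_j\to0$ locally uniformly.

For the opposite direction, apply Lemma \ref{l:fatou} and recurrence on
$\Omega'$. We find $\gamma_j'\in\Gamma'$ such that $P(\gamma_j'w,T)$ converges,
locally uniformly in $w$, to a fixed polynomial with simple roots. Selecting
one root gives holomorphic maps $g_j$, on an exhausting sequence of open sets,
with $f\circ g_j=\gamma_j'$. They are injective, and
$\psi_{g_j}=-\psi_f\circ g_j\leq0$. Lemma \ref{l:schwarz} with $r\to\infty$
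shows that $\psi_{g_j}\to0$ locally uniformly.
\end{proof}

\section{Self-maps close to the identity}\label{s:id}

Let $\Omega=S\times N$ be as in Theorem \ref{t:split}. We call a holomorphic
self-map of $\Omega$ \emph{vertical} if it preserves the $S$-coordinate. Let
$\mathcal K$ be the set of locally uniform limits
\[
W=\lim_j(F_j-\id)/\varepsilon_j,
\]
where the $F_j$ are vertical and $\varepsilon_j\to0^+$. It is a closed cone of
holomorphic vector fields tangent to $N$, and it is invariant under
$\Aut(\Omega)$. For such a limit,
\begin{equation}\label{eq:lin}
\psi_{F_j}/\varepsilon_j\to\psi_W\quad\text{locally uniformly}.
\end{equation}

Fix a closed Euclidean ball $E\subset\Omega$, and write $\|\cdot\|_L$ for the
Euclidean sup norm on a set $L$. The first part of the next lemma uses
H.~Cartan's classical iteration argument.

\begin{lemma}\label{l:cone}
Let $L\subset\Omega$ be compact.
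\begin{enumerate}
\item There is $C_L$ such that $\|F-\id\|_L\leq C_L\|F-\id\|_E$ for every
holomorphic self-map $F$ with $\|F-\id\|_E$ small enough.
\item If $0\neq W\in\mathcal K$, then $\psi_W>0$ everywhere. Moreover,
$\|W\|_L\leq C_L'\,m_{\psi_W}(z)$ for all $z\in E$, with $C_L'$ independent of
$W$.
\item For $W\in\mathcal K$ and $t>0$, there is a holomorphic map
$\phi_t\colon\Omega\to\overline\Omega$ that agrees with the time $t$ flow of
$W$ wherever the latter is defined.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varepsilon=\|F-\id\|_E>0$, and let $c>0$ be small. For
$i\leq k\coloneqq\lfloor c/\varepsilon\rfloor$, the iterate $F^i$ is within $c$
of the identity on the concentric ball of half the radius of $E$. All iterates
are uniformly bounded. By Vitali's theorem, we can choose $c$, depending only
on $L$, so that $\|dF^i-\id\|\leq\frac12$ on a fixed neighbourhood of $L$. For
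$z\in L$ and $\varepsilon$ small, each term of
\[
F^k(z)-z=\sum_{i<k}\bigl(F^i(F(z))-F^i(z)\bigr)
\]
then differs from $F(z)-z$ by at most $\frac12|F(z)-z|$. Hence $k|F(z)-z|$ is
at most twice the Euclidean diameter of $\Omega$.

(2) By Lemma \ref{l:schwarz} and \eqref{eq:lin}, $\psi_W\geq0$. If it vanishes
somewhere, then it vanishes identically, by \eqref{eq:field} and the strong
maximum principle. In that case $W$ is an element of $\fg$ tangent to $N$, so
$W=0$. By (1) and Montel's theorem, $\{W\in\mathcal K\mid\|W\|_E=1\}$ is
compact. The inequality follows.

(3) Take a subsequential limit of the uniformly bounded maps
$F_j^{\lfloor t/\varepsilon_j\rfloor}$. It agrees with the flow by the
convergence of Euler's method.
\end{proof}

\begin{proposition}\label{p:escape}
Let $0\neq W\in\mathcal K$. From any starting point, almost surely
$m_{\psi_W}(Z_t)\to\infty$ as $t\to\infty$ through the times with
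$Z_t\in\Gamma E$.
\end{proposition}

\begin{proof}
Otherwise there is $R$ such that, with positive probability, there are times
$t_i\to\infty$ with $Z_{t_i}\in\gamma_iE$ and $m_{\psi_W}(Z_{t_i})\leq R$. By
Lemma \ref{l:cone}(2), the fields $\gamma_i^*W$ are bounded on each compact set
in terms of $R$. So there is $\tau_0=\tau_0(R)>0$ such that the flow of $W$
from $Z_{t_i}$ exists and stays in $B(Z_{t_i},1)$ up to time $\tau_0$.

The Euclidean diameters of these balls tend to zero. Thus, for each
$\tau\leq\tau_0$, the bounded holomorphic map $\phi_\tau-\id$ has Brownian
limit zero with positive probability. Lemma \ref{l:fatou} gives
$\phi_\tau=\id$ for all these $\tau$. Hence $W=0$, a contradiction.
\end{proof}

\section{Stationary limits, Proofs of Theorem \ref{t:main} and its corollaries}
\label{s:proof}

Let $f\colon\Omega\to\Omega'$ be as in Theorem \ref{t:main}. By Proposition
\ref{p:rescale} the two domains are biholomorphic. We identify them and write
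$f=(f_S,f_N)$ on $\Omega=S\times N$.

\begin{theorem}\label{t:rigid}
There is $\theta\in\Aut(N)$ such that $f_N(s,y)=\theta(y)$.
\end{theorem}

\begin{proof}
Consider the vertical map $F(s,y)=(s,f_N(s,y))$. Automorphisms of $\Omega$ are
products, so it suffices to show that $F$ is an automorphism. Suppose that it
is not.

\smallskip
\emph{Step 1. Limits of the volume defect.}
Let $(\gamma_j)$ be good. By Proposition \ref{p:rescale}, after passing to a
subsequence we have $\alpha_jf\gamma_j\to\id$ for suitable
$\alpha_j\in\Aut(\Omega)$. The maps
\[
F_j\coloneqq(\gamma_{j,S}^{-1}\times\alpha_{j,N})\circ F\circ\gamma_j
\]
are vertical, tend to the identity, and differ from it. In particular, the
Jacobian of $F$ is not identically zero, and $\psi_{F_j}=\psi_F\circ\gamma_j$.
Put $\varepsilon_j=\|F_j-\id\|_E$. By Lemma \ref{l:cone} and \eqref{eq:lin},
along a further subsequence,
\begin{equation}\label{eq:limit}
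\varepsilon_j\to0,\qquad
(\psi_F\circ\gamma_j)/\varepsilon_j\to\psi_W>0\quad\text{locally uniformly},
\end{equation}
for some nonzero $W\in\mathcal K$.

By \eqref{eq:super} and Lemma \ref{l:harnack}, the function
$u\coloneqq\log m_{\psi_F}$ is therefore finite and $\Lambda$-Lipschitz on all
of $\Omega$.

Let $L\subset\Omega$ be compact. By \eqref{eq:good} and \eqref{eq:limit},
almost surely $u(Z_k)\to-\infty$ along the integers $k$ with $Z_k\in\Gamma L$.
The probability $\PP(Z_k\notin\Gamma L)$ is independent of $k$, and it is small
for large $L$. Hence
\begin{equation}\label{eq:decay}
u(Z_k)\to-\infty\quad\text{in probability}.
\end{equation}

\smallskip
\emph{Step 2. A stationary measure of nonpositive drift.}
Let $\mathcal V$ be the compact metrizable space of $\Lambda$-Lipschitz
functions on $\Omega$ modulo constants. Put
$\mathcal X=(\Omega\times\mathcal V)/\Gamma$, where
$\gamma(z,v)=(\gamma z,v\circ\gamma^{-1})$. The rule $[z,v]\mapsto[Z_1,v]$,
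with $Z_0=z$, defines a Markov chain on $\mathcal X$. Its transition operator
preserves bounded continuous functions.

Let $\nu_K$ be the average of the laws of $[Z_k,u]$ under $\PP$, for
$0\leq k<K$. Each $\nu_K$ projects to the normalized volume of
$\Omega/\Gamma$, so these measures are tight. Any subsequential limit $\nu$ is
a stationary probability measure with the same projection.

By \eqref{eq:radial}, the function $b[z,v]=\EE_zv(Z_1)-v(z)$ is bounded and
continuous. We have
\[
\int b\,d\nu_K=\EE\,\frac{u(Z_K)-u(Z_0)}{K}.
\]
The random variables on the right are bounded in $L^2$ by \eqref{eq:radial}.
Their positive parts tend to zero in probability by \eqref{eq:decay}. Therefore
\begin{equation}\label{eq:nonpos}
\int b\,d\nu\leq0 .
\end{equation}

\smallskip
\emph{Step 3. For $\nu$-almost every $[z,v]$, there is a nonzero
$W\in\mathcal K$ with $v=\log m_{\psi_W}$ modulo constants.}
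Let $\mathcal X(c,R)$ be the closure of $\{[z,u]\mid z\in G(c,R)\}$. By
\eqref{eq:good} and weak convergence,
\[
\nu(\mathcal X(c,R))\geq\PP\bigl(|(D\circ f)_\infty|>c\bigr).
\]
These sets decrease with $R$, and the right side tends to $1$ as $c\to0$. So
almost every $[z,v]$ lies in $\bigcap_R\mathcal X(c,R)$ for some $c>0$. For
such a point, $v=\lim u\circ\gamma_j$ in $\mathcal V$ along a good sequence.
The claim follows from \eqref{eq:limit}.

\smallskip
\emph{Step 4. The drift is positive.}
Choose $[Z_0,v]$ according to $\nu$ and run Brownian motion. This gives a
shift-invariant probability measure on
$(\Omega^{\mathbb N}\times\mathcal V)/\Gamma$. By Birkhoff's theorem,
\[
\chi=\lim_k\frac{v(Z_k)-v(Z_0)}{k}
\]
exists almost surely, is shift-invariant, and has expectation $\int b\,d\nu$.

Condition on $Z_0\in\Gamma E$, and let $0=k_0<k_1<\cdots$ be the successive
visits to $\Gamma E$. By ergodicity on $\Omega/\Gamma$, the ratio $k_i/i$ has a
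finite limit. The increments $v(Z_{k_{i+1}})-v(Z_{k_i})$ form a stationary
sequence. By Step 3 and Proposition \ref{p:escape}, its partial sums
$\Sigma_i$ tend to $+\infty$ almost surely.

Kesten's theorem \cite{Kes75} states that the partial sums of a stationary
sequence satisfy $\liminf\Sigma_i/i>0$ almost surely on the event
$\Sigma_i\to+\infty$. Hence $\chi>0$ almost surely on $\{Z_0\in\Gamma E\}$.
Almost every path visits $\Gamma E$, so $\chi>0$ almost surely. This
contradicts \eqref{eq:nonpos}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:rigid}, $f_S(\cdot,y)$ is a proper self-map of $S$ for every
$y\in N$. By \cite{Seo18}, a proper self-map of a bounded symmetric domain is,
up to a permutation, a product of proper maps between its irreducible factors.
These are biholomorphisms on the factors of dimension at least two
\cite{Ale77,HN84} (see also \cite{BJ14}), and finite Blaschke products on the
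discs.

It remains to show that $f_S$ does not depend on $y$. In the Harish-Chandra
realization, each $f_S(\cdot,y)$ extends continuously to $\overline S$ and
preserves the Shilov boundary, which lies on a Euclidean sphere. For $\zeta$ in
the Shilov boundary, the map $y\mapsto\lim_{t\to1}f_S(t\zeta,y)$ is holomorphic
by Montel's theorem. It takes values in a sphere, so it is constant. The maps
$f_S(\cdot,y)$ thus agree on the Shilov boundary, and hence on $S$.

Let $\Omega_0$ be the product of $N$ and the factors of $S$ other than discs.
Absorbing the permutation of the discs and the automorphism of $\Omega_0$ into
the identification of $\Omega'$, we obtain the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:self}]
If $\Omega\cong\DD\times\Omega_1$, then $(\zeta,y)\mapsto(\zeta^2,y)$ is proper
and not injective. Otherwise $m=0$ in Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:qp}]
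Let $X=\Omega/\Gamma$ be quasi-projective, and take a compactification with
normal crossing boundary. Apply Lemma \ref{l:schwarz} to the inclusion of a
chart $(\DD^*)^k\times\DD^{n-k}$, with its complete Poincar\'e metric, in $X$.
It bounds $\omega^n$ by the Poincar\'e volume form, which is integrable on
smaller polydiscs. Finitely many of these cover $X$, so $X$ has finite volume.
\end{proof}

\section{Examples}\label{s:ex}

We first show that a noncompact automorphism group cannot replace the volume
hypothesis.

\begin{example}\label{e:sym}
The symmetrized bidisc $\DD^2/\mathfrak S_2$ is a simply connected bounded
pseudoconvex domain with automorphism group $\Aut(\DD)$ \cite{JP04}. It has no
disc factor, since otherwise it would be the bidisc. Nevertheless, every
Blaschke product of degree at least two induces a non-injective proper
self-map.
\end{example}

Bounded holomorphic functions are also essential.

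\begin{example}\label{e:fermat}
Squaring the coordinates maps the Fermat surface of degree $10$ onto the Fermat
surface of degree $5$. Both are simply connected compact K\"ahler--Einstein
manifolds of negative Ricci curvature, and the map is finite of degree $8$.
\end{example}

Finally, the theorem has content in dimension one, for domains that are not
hyperconvex.

\begin{example}
Let $O,O'\subset\DD$ be orbits of two cocompact torsion-free Fuchsian groups.
Their complements in $\DD$ have finite covolume and no disc factor. By
Corollary \ref{c:self}, a finite Blaschke product $b$ with $b^{-1}(O')=O$ is a
M\"obius transformation.
\end{example}

\end{document}
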